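# A gapless glass phase of the quantum Sherrington–Kirkpatrick model at zero temperature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Sherrington–Kirkpatrick model in a transverse field $b$, in the macroscopic limit followed by the zero-temperature limit. A single-spin problem determines a critical field $b_c\in[1,2]$ below which, and not above which, there is spin-glass order. We prove that the glass has no excitation gap for all $b$ in an interval $(b_c-\delta,b_c)$, although the model has no continuous symmetry. More precisely, the local susceptibility at imaginary frequency obeys $\chi(0)-\chi(\omega)\ge|\omega|/4$ for $|\omega|\le1$. Hence the low-energy spectral weight is at least Ohmic, and the spin autocorrelation cannot approach its plateau faster than $\tau^{-2}$. This confirms, near the critical field and as a lower bound, a prediction of Read, Sachdev, and Ye and of Andreanov and Müller. The cause is marginal stability: the Parisi measure is supported on an interval at all sufficiently low temperatures. Our main tools are reflection positivity, a random-current inequality, and a new criterion excluding gaps in the support of a Parisi measure.

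**Contents**

1. Introduction and definition of the model
2. A single spin with retarded self-interaction
3. The reduction of the macroscopic limit to a single spin
4. A criterion for marginal stability
5. The critical field
6. The absence of a gap below the critical field
7. Concluding remarks and open problems

Appendix A. The random-current inequality

## 1 Introduction and definition of the model

A quantum magnet with only a discrete symmetry usually has an excitation gap on both sides of its quantum critical point. Mean-field spin glasses are believed to be an exception. Their ordered states should be only marginally stable. Excitations of arbitrarily low energy should then exist in a whole phase, without fine tuning and without Goldstone modes.

The standard model for this phenomenon is the Sherrington–Kirkpatrick (SK) model in a transverse field $b>0$. Its Hamiltonian on $(\mathbb C^2)^{\otimes N}$ is

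$$\boxed{H_N:=-b\sum_{i=1}^N S_i^x-\frac1{\sqrt N}\sum_{1\le i<j\le N}g_{ij}S_i^zS_j^z}\tag{1.1}$$

Here $S_i^x,S_i^z$ are Pauli matrices and the $g_{ij}$ are independent standard Gaussian variables with expectation $\mathbb E$. The disorder strength is the unit of energy.

Let $\langle\cdot\rangle$ be the Gibbs expectation at reciprocal temperature $\beta$. The excitations created by a single spin are recorded by the autocorrelation

$$K_{N,\beta}(\tau):=\mathbb E\big\langle e^{|\tau|H_N}S_1^z\,e^{-|\tau|H_N}S_1^z\big\rangle\qquad(|\tau|\le\beta/2).\tag{1.2}$$

This function equals $1$ at $\tau=0$, is $2b$-Lipschitz, and is completely monotone on $(0,\beta/2)$. We call $K$ a *zero-temperature autocorrelation* if it arises as a locally uniform limit along subsequences, first $N\to\infty$ and then $\beta\to\infty$. Such limits exist by compactness, and our results hold for all of them. By Bernstein's theorem

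$$K(\tau)=\int_{[0,\infty)}e^{-E|\tau|}\rho(dE)\tag{1.3}$$

with a probability measure $\rho$, the *local spectral measure*. Its atom $q_{\rm EA}:=\rho(\{0\})=K(\infty)$ is the Edwards–Anderson order parameter. The rest of $\rho$ describes excitations and determines the *local susceptibility*

$$\chi(\omega):=\int_{\mathbb R}\cos(\omega\tau)\big(K(\tau)-q_{\rm EA}\big)\,d\tau=\int_{(0,\infty)}\frac{2E}{E^2+\omega^2}\,\rho(dE).\tag{1.4}$$

An excitation gap means that $\rho((0,E])=0$ for some $E>0$. It implies $\chi(0)-\chi(\omega)=O(\omega^2)$.

Miller and Huse [MH93] argued that the gap of the paramagnet closes at a critical field $b_c\approx1.5$, and that $\rho$ has there an *Ohmic* density, proportional to $E$. Read, Sachdev, and Ye [RSY95] found within a Landau theory that this behavior persists below $b_c$. Andreanov and Müller [AM12] derived it deep in the glass from the marginal stability of the replica solution; see also [KZL23, TSS23]. These arguments are not rigorous.

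The aim of this paper is to prove that a gapless glass phase exists. Our main result, Theorem 6.2, states that

$$q_{\rm EA}>0\quad\text{and}\quad\chi(0)-\chi(\omega)\ge|\omega|/4\qquad(|\omega|\le1)$$

for all $b$ in an interval $(b_c-\delta,b_c)$. On the way we reduce the model to a single spin (Theorem 3.2), give a criterion for marginal stability (Theorem 4.1), and verify it near $b_c$ uniformly in the temperature (Theorem 5.2). We do not prove a matching upper bound, and we do not prove gaplessness for fields far below $b_c$.

Earlier rigorous work on (1.1) concerns the free energy and the overlaps. Crawford [Cr07] proved that the macroscopic free energy exists. Leschke, Rothlauf, Ruder, and Spitzer [LRRS21] determined it for $\beta<1$. Variational formulas for all $\beta$ are due to Adhikari and Brennecke [AB20] and to Manai and Warzel [MW25]; we use the latter. Replica symmetry is broken for weak fields [LMRW21], and replica order is absent for $b>4$ [MW26b]. The phase boundary is known for a self-overlap-corrected variant [MW26a]. In the classical case $b=0$, the support of the Parisi measure was shown to be an interval by Zhou [Zh25] near the critical temperature, by Lopatto [Lo26] for all $\beta>1$, and by Chen [Ch26] at zero temperature. We know of no previous rigorous result on the low-frequency spectrum of the quantum glass.

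## 2 A single spin with retarded self-interaction

In this section we collect three inequalities for the model to which (1.1) will be reduced. Let $\mathbb T:=\mathbb R/\beta\mathbb Z$, identified with $[-\beta/2,\beta/2]$. Let $\nu$ be the law of a path $\sigma:\mathbb T\to\{-1,1\}$ that has a uniformly random initial sign and flips at the points of a Poisson process of rate $b$, conditioned on an even number of points.

A *kernel* is a bounded, even, measurable function $D\ge0$ on $\mathbb T$. For $x\in\mathbb R$ put

$$\varphi_D(x):=\frac1\beta\ln\int\nu(d\sigma)\exp\Big(\frac12\iint D(t-t')\sigma_t\sigma_{t'}\,dt\,dt'+x\int\sigma_t\,dt\Big).\tag{2.1}$$

Let $\langle\cdot\rangle_{D,x}$ be the corresponding expectation, and define

$$G_{D,x}(\tau):=\langle\sigma_0\sigma_\tau\rangle_{D,x}-\langle\sigma_0\rangle_{D,x}^2,\qquad G_D:=G_{D,0},\qquad\chi[D]:=\int G_D.$$

Then $\varphi_D'(x)=\langle\sigma_0\rangle_{D,x}$ and $\varphi_D''(x)=\int G_{D,x}$.

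Discretizing time exhibits this model as a limit of Ising ferromagnets. So the Griffiths, FKG, and GHS inequalities apply. In particular, $\langle\sigma_0\sigma_\tau\rangle_{D,x}$ increases with $D$ and $|x|$, while $G_{D,x}(\tau)\ge0$ decreases with $|x|$. Comparison with $D=0$ gives the second of the bounds

$$0<\varphi_D''\le\chi[D],\qquad\langle|\sigma_\tau-\sigma_0|\rangle_{D,x}\le2b|\tau|.\tag{2.2}$$

**Lemma 2.1 (Removing a part of the kernel).** *For kernels $D_1\le D$ and all $x$ we have, pointwise,*

$$G_{D,x}\le G_{D_1}+G_{D_1}*(D-D_1)*G_{D,x}.\tag{2.3}$$

The proof is given in Appendix A. It is important that the field $x$ is retained in the last factor.

**Lemma 2.2 (Strict growth of the susceptibility).** *There is a nondecreasing function $c:(0,1]\to(0,\infty)$ with the following property. If $\beta\ge1$, $b\in[\frac12,2]$, and $D_1\le D_2\le1$ are kernels with $\int D_2\le1$ and $\int(D_2-D_1)\ge a$, then $\chi[D_2]-\chi[D_1]\ge c(a)$.*

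*Proof.* Put $\Delta:=D_2-D_1$ and $D_\theta:=D_1+(\theta-1)\Delta$ for $\theta\in[1,2]$. Then

$$\frac{d}{d\theta}\chi[D_\theta]=\frac12\int du\,\Delta(u)\iint dt\,dt'\,\mathrm{Cov}_{D_\theta,0}(\sigma_t\sigma_{t'},\sigma_0\sigma_u),$$

and the covariance is nonnegative.

Let $|u|\ge a/4$, and condition on the path outside the interval of length $a/4$ centered at $u$. The law inside has a density between $e^{-1}$ and $e$ with respect to the free bridge. The free bridge takes either value at $u$ with a probability bounded below in terms of $a$ alone. Hence $1-G_{D_\theta}(u)\ge\eta$ with some $\eta=\eta(a)\in(0,1]$.

If $|t|,|t'-u|\le h:=\eta/32$, then by (2.2) the covariance is at least $1-G_{D_\theta}(u)^2-8bh\ge\eta/2$. Since $\int_{|u|\ge a/4}\Delta\ge a/2$, the derivative is at least $ah^2\eta/2$. ∎

We call a kernel *reflection positive* if $D(\tau)=\int_{[0,\infty)}\cosh\big(E(\beta/2-|\tau|)\big)\varrho(dE)$ with a positive measure $\varrho$. We write $\widehat D(\omega):=\int\cos(\omega\tau)D(\tau)\,d\tau$.

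**Lemma 2.3 (Frequency dependence of the response).** *Let $D$ be reflection positive, $G:=G_{D,x}$, and $\omega\in(2\pi/\beta)\mathbb Z$. Then*

$$\widehat G(0)-\widehat G(\omega)\ge\widehat G(0)\,\widehat G(\omega)\Big(\widehat D(0)-\widehat D(\omega)+\frac{\omega^2}{4b}\Big).\tag{2.4}$$

*Proof.* Let $\omega\ne0$. By uniform approximation we may assume that $D=\sum_{k=1}^n\lambda_k^2c_k$ with $\widehat c_k(\omega)=(\omega^2+E_k^2)^{-1}$ and $E_k>0$. Then $\langle\cdot\rangle_{D,x}$ is the spin marginal of the thermal path measure of

$$h:=-bS^x-xS^z+\sum_k\big(\tfrac12p_k^2+\tfrac12E_k^2y_k^2-\lambda_ky_kS^z\big).$$

Let $\mathbf G(\omega)$ be the matrix of Fourier coefficients of the truncated correlations of $(A_0,\dots,A_n):=(S^z,y_1,\dots,y_n)$. Given $\sigma$, the paths $y_k$ are independent Gaussians with means $\lambda_kc_k*\sigma$ and covariances $c_k$. With $u:=(1,0,\dots,0)$ this gives

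$$(u,\mathbf G(\omega)^{-1}u)=\widehat G(\omega)^{-1}+\widehat D(\omega),\tag{2.5}$$

and the same identity holds at frequency zero.

Expansion in a real eigenbasis of $h$ gives $\mathbf G(\omega)=V^*(L+\omega^2)^{-1}V$ and $\mathbf G(0)\ge V^*L^{-1}V$. Here $L$ is multiplication by the squared nonzero energy differences, and

$$V^*V=\big(\langle[A_j,[h,A_k]]\rangle\big)_{j,k}=\mathrm{diag}\big(4b\langle S^x\rangle,1,\dots,1\big).$$

Therefore

$$(u,\mathbf G(\omega)^{-1}u)=\min_{V^*\psi=u}(\psi,(L+\omega^2)\psi)\ge(u,\mathbf G(0)^{-1}u)+\omega^2(u,(V^*V)^{-1}u).$$

The last term is at least $\omega^2/(4b)$. Together with (2.5) this is the claim. ∎

**Remark 2.4.** Lemma 2.1 is of Simon–Lieb type [Si80, Li80]; a related bound in a field is due to Graham [Gr82]. Lemma 2.3 uses the double commutator in the manner of Falk and Bruch [FB69].

## 3 The reduction of the macroscopic limit to a single spin

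In this section $\beta$ and $b$ are arbitrary and fixed. We write $(\cdot,\cdot)$ and $\|\cdot\|$ for the scalar products and norms of $L^2(\mathbb T)$ and $L^2(\mathbb T^2)$. Elements of the latter space are also viewed as operators.

By the Poisson–Feynman–Kac formula [LRRS21, App. B], the Gibbs state is described by the measure $\mathcal G\propto e^U\nu^{\otimes N}$ on $N$ paths, where $U:=N^{-1/2}\sum_{i<j}g_{ij}(\sigma_i,\sigma_j)$. For two replicas $\sigma,\sigma'$ define

$$C:=\frac1N\sum_i\sigma_i\otimes\sigma_i,\qquad C':=\frac1N\sum_i\sigma'_i\otimes\sigma'_i,\qquad Q:=\frac1N\sum_i\sigma_i\otimes\sigma_i'.$$

Then $K_{N,\beta}(t-t')=\mathbb E\,\mathcal G[C(t,t')]$. After addition of an irrelevant random constant, $U$ has covariance $N\|Q\|^2/2$. For symmetric $y\in L^2(\mathbb T^2)$ put

$$P_N(y):=\frac1N\mathbb E\ln\int\nu^{\otimes N}(d\sigma)\exp\Big(U-\frac N4\|C\|^2+\frac N2(y,C)\Big).$$

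Let $\pi$ be an increasing step function on $[0,1]$ whose values are positive operators with $|\pi(s)(t,t')|\le1$. The Parisi functional is

$$\mathcal P(\pi,y):=\mathbb E\ln\sum_\alpha w_\alpha\int\nu(d\sigma)\,e^{(z_\alpha,\sigma)+\frac12(y-\pi(1),\,\sigma\otimes\sigma)}+\frac14\int_0^1\|\pi(s)\|^2ds.$$

Here $(w_\alpha)$ is the Ruelle cascade associated with the steps of $\pi$, and $(z_\alpha)$ is the centered Gaussian field whose covariance at each level of the cascade is the corresponding value of $\pi$; see [Pa13, MW25]. The functional is Lipschitz continuous in $\pi$ with respect to $\int_0^1\|\cdot\|\,ds$. We quote the following from [MW25, Sect. 2], with time rescaled.

**Proposition 3.1 (Manai–Warzel).** *For every positive operator $y\in L^2(\mathbb T^2)$ we have $\lim_NP_N(y)=P(y):=\inf_\pi\mathcal P(\pi,y)$. Moreover,*

$$F:=\lim_{N\to\infty}\frac1N\mathbb E\ln\int e^U\,d\nu^{\otimes N}=\sup_{y\ge0}\Big(P(y)-\frac14\|y\|^2\Big).\tag{3.1}$$

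Let $\mathcal M$ be the set of maximizers in (3.1).

Suppose that each $\pi(s)$ is a constant function on $\mathbb T^2$. Let $\mu$ be the law of this constant for uniform $s$, and put $q:=\max\operatorname{supp}\mu$. Then the functional takes the familiar scalar form, which extends continuously to all probability measures $\mu$ on $[0,1]$:

$$\mathcal P(\mu,y)=\beta\,\Phi(0,0)+\frac{\beta^2}4\int t^2\mu(dt).$$

Here $\Phi$ solves

$$\Phi_t+\tfrac12\big(\Phi_{xx}+m\Phi_x^2\big)=0,\qquad m(t):=\beta\mu([0,t]),\qquad\Phi(t,\cdot)=\varphi_{y-t}\ \text{ for }t\in[q,1],\tag{3.2}$$

with (2.1) read for a function of two times. The function $\Phi(t,\cdot)$ is even and strictly convex, $|\Phi_x|<1$, and all higher $x$-derivatives are bounded. With a Brownian motion $W$ define

$$dX_t=m(t)\Phi_x(t,X_t)\,dt+dW_t,\qquad X_0=0,\qquad\Gamma(t):=\mathbb E\,\Phi_x(t,X_t)^2.$$

Itô's formula gives $\Gamma'(t)=\mathbb E\,\Phi_{xx}(t,X_t)^2$, and $\Gamma(0)=0$.

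The first variation of $\mathcal P$ with respect to $m$ is $\frac\beta2(\Gamma(t)-t)$. So a minimizer $\mu$ is supported on the minima of $s\mapsto\int_s^1(\Gamma(t)-t)\,dt$. This yields the standard conditions [AC15, JT17]

$$\Gamma(t)=t\ \text{ and }\ \Gamma'(t)\le1\ \text{ on }\operatorname{supp}\mu,\qquad\int_a^{a'}(\Gamma(t)-t)\,dt=0\ \text{ for }a,a'\in\operatorname{supp}\mu.\tag{3.3}$$

We call $(D,\mu)$ a *solution* if $D\le1$ is a reflection-positive kernel, $\mu$ minimizes $\mathcal P(\cdot,q+D)$, and

$$D=\mathbb E\,G_{D,X}\qquad\text{with }X:=X_q.\tag{3.4}$$

Since $\Phi(q,\cdot)=\varphi_D$, every solution satisfies

$$q+D(\tau)=\mathbb E\langle\sigma_0\sigma_\tau\rangle_{D,X},\qquad\int D=\mathbb E\,\varphi_D''(X)\le\Gamma'(q)^{1/2}\le1.\tag{3.5}$$

In particular, $D$ is $2b$-Lipschitz. As it decreases in $|\tau|$, it also obeys $D(\tau)\le1/(2|\tau|)$.

**Theorem 3.2 (On the optimal self-overlaps).**

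*(a) Every $K\in\mathcal M$ has the form $K(t,t')=q+D(t-t')$ for a solution $(D,\mu)$.*

*(b) Every limit point of $K_{N,\beta}$ as $N\to\infty$ is a mixture of such functions $q+D$.*

*Proof.* **Step 1: Admissible overlaps.** Let $\mathbf P:=\mathbb E\,\mathcal G^{\otimes2}$. Call a sequence of events *negligible* if its $\mathbf P$-probability is exponentially small in $N$.

Outside an exponentially unlikely set of couplings we have $\sup|U|=O(N)$. So it is negligible that the mean number of jumps per path exceeds a suitable constant. Otherwise the triple $(C,C',Q)$ lies in a fixed compact set, by the Kolmogorov–Riesz theorem. Call a triple *admissible* if none of its neighborhoods is negligible. The set $\mathcal A$ of admissible triples is compact, and every closed set disjoint from it is negligible.

For a positive operator $K$, let $\mathcal G_K$ be the Gibbs measure underlying $P_N(K)$. Completing the square gives

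$$\frac{d\mathcal G_K}{d\mathcal G}=\exp\Big(N\Big[F-P(K)+\tfrac14\|K\|^2-\tfrac14\|C-K\|^2+o(1)\Big]\Big).\tag{3.6}$$

The term $o(1)$ is independent of the paths. By Gaussian concentration, its modulus exceeds a given positive number only with exponentially small probability.

If $K\notin\mathcal M$, then (3.6) is exponentially large near $C=K$, so a neighborhood of $K$ is negligible. Hence admissible triples have $C,C'\in\mathcal M$. This reduces (b) to (a).

From now on fix $K\in\mathcal M$. Let $\mathcal A_K$ be the set of admissible triples with $C=C'=K$. By (3.6) we have:

(∗) Every closed set disjoint from $\mathcal A_K$ has exponentially small $\mathcal G_K^{\otimes2}$-measure, with probability tending to one.

In particular, $\mathcal A_K\neq\emptyset$ and $\mathbb E\,\mathcal G_K[C]\to K$.

**Step 2: Admissible overlaps $Q$ are constant.** For smooth real functions $f_i$ on $\mathbb T$ and all couplings,

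$$\mathcal G\Big[\exp\sum_i(\dot f_i,\sigma_i)\Big]\le\exp\Big(b\sum_i\int(\cosh2f_i-1)\Big).\tag{3.7}$$

Indeed, after integration by parts each jump of $\sigma_i$ acquires a factor $e^{\pm2f_i(t)}$. So the unnormalized left side is a time-ordered trace in which $S_i^x$ is replaced by an operator with Hermitian part $\cosh(2f_i(t))S_i^x$. Now use the Trotter formula, Hölder's inequality for Schatten norms, and $\|e^A\|_p\le\|e^{\operatorname{Re}A}\|_p$ [Bh97, Thm. IX.3.1]. They bound this trace by the geometric mean over $t$ of the partition functions with transverse fields $b\cosh2f_i(t)$. This proves (3.7), a form of Gaussian domination [DLS78].

Take $f_i=\lambda(e,\sigma_i')f$ with fixed smooth $e,f$ and $|\lambda|\le1$. Then (3.7) bounds the expectation of $\exp(\lambda N(\dot f\otimes e,Q))$ by $\exp(O(N\lambda^2))$. So admissible triples have $(\dot f\otimes e,Q)=0$. Exchanging the replicas shows that $Q$ is a constant. We put

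$$r:=\max\{Q:(K,K,Q)\in\mathcal A\}.$$

By the spin-flip symmetry of one replica, $|Q|\le r$ on $\mathcal A_K$.

**Step 3: The Parisi order parameter is scalar, and $q\le r$.** Let $\Pi$ be the projection onto the functions of mean zero. Let $\zeta$ be one of the convex functions

$$\zeta_0(Q):=\tfrac12\|\Pi Q\Pi\|^2,\qquad\zeta_p(Q):=\Big(\beta^{-2}\iint Q\Big)^p\quad(p=2,4,\dots).$$

Then $N\zeta(Q)$ is the covariance of a centered Gaussian field $U'$, which we take independent of $U$. Add $\sqrt\varepsilon\,U'-\varepsilon N\zeta(C)/2$ to the exponent in $P_N(K)$. Call the result $P_N^\varepsilon$ and its Gibbs measure $\mathcal G^\varepsilon$.

Put $\xi:=\frac12\|\cdot\|^2+\varepsilon\zeta$. We apply Guerra's interpolation [Gu03] between this model and $N$ independent spins in the cascade field of $\pi$. Along it the self-overlap terms cancel. The derivative is the average of $\frac12[(\pi(s),Q)-\xi(Q)]$, where the level $s$ of the two replicas is uniformly distributed. Convexity of $\zeta$ gives

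$$(\pi,Q)-\xi(Q)\le\tfrac12\|\pi\|^2-\varepsilon\zeta(\pi)+\tfrac12\varepsilon^2\|\nabla\zeta(\pi)\|^2.$$

Hence, uniformly in $\pi$ and $N$,

$$P_N^\varepsilon\le\mathcal P(\pi,K)-\frac\varepsilon2\int_0^1\zeta(\pi(s))\,ds+O(\varepsilon^2).\tag{3.8}$$

On the other hand, Gaussian integration by parts gives

$$\frac{d}{d\varepsilon}P_N^\varepsilon=-\frac12\mathbb E\,(\mathcal G^\varepsilon)^{\otimes2}[\zeta(Q)].$$

Together with Jensen's inequality, it also shows that the mean relative entropy of $\mathcal G^\varepsilon$ with respect to $\mathcal G_K$ is $O(\varepsilon N)$. By the entropy inequality, each set in (∗) therefore has mean $(\mathcal G^\varepsilon)^{\otimes2}$-measure $O(\varepsilon)$ as $N\to\infty$. Thus

$$\liminf_NP_N^\varepsilon\ge P(K)-\frac\varepsilon2\max_{\mathcal A_K}\zeta(Q)-o(\varepsilon).$$

Comparison with (3.8) shows that every minimizing sequence for $\mathcal P(\cdot,K)$ satisfies

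$$\limsup_n\int_0^1\zeta(\pi_n(s))\,ds\le\max_{\mathcal A_K}\zeta(Q).\tag{3.9}$$

For $\zeta_0$ the right side vanishes. Let $\bar\pi$ denote the mean value of $\pi(s)$ over $\mathbb T^2$. Positivity of $\pi(s)$ gives $\|\pi-\bar\pi\|^2\le\|\Pi\pi\Pi\|^2+2\beta\|\Pi\pi\Pi\|$. So $(\bar\pi_n)$ is also minimizing, and $P(K)=\min_\mu\mathcal P(\mu,K)$.

Fix a minimizer $\mu$. Apply (3.9) with $\zeta_p$ to step approximations of $\mu$. This gives $\int t^p\mu(dt)\le r^p$ for all even $p$, and therefore $q\le r$.

**Step 4: Self-consistency and unique continuation.** The function $P_N$ is convex, and its gradient at $K$ tends to $K/2$. Guerra's bound $P_N(y)\le\mathcal P(\mu,y)$ holds for every symmetric $y$. Hence

$$\mathcal P(\mu,y)\ge\mathcal P(\mu,K)+\tfrac12(y-K,K).$$

So $K$ is a fixed point of $\Psi:=2\nabla_y\mathcal P(\mu,\cdot)$. Differentiating (3.2) with respect to its final condition, we obtain

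$$K=\Psi(K)=\mathbb E\langle\sigma\otimes\sigma\rangle_{K-q,X_q}.\tag{3.10}$$

In particular, $K$ is continuous.

In the cascade representation, $\mathcal P(\mu,K+y)-\mathcal P(\mu,K)$ is the mean logarithm of a Gibbs average of $e^{(y,\sigma\otimes\sigma)/2}$. Since $\|\sigma\otimes\sigma\|=\beta$, this is holomorphic and bounded for complex $y$ with $\|y\|<1/\beta$. Its Hessian at $y=0$ is a positive operator with trace at most $\beta^2/4$. These bounds are uniform over finitely supported $\mu$ and pass to all $\mu$. So $\Psi$ is analytic near $K$, and $\Psi'(K)$ is compact.

Let $T_s$ be the simultaneous shift of both times; it commutes with $\Psi$. Let $\Lambda$ project onto the trigonometric polynomials of a degree so large that $\|(1-\Lambda)\Psi'(K)\|<1$. By the analytic implicit function theorem, all fixed points $y$ near $K$ satisfy $y=h(\Lambda y)$ with an analytic map $h$. This applies to $y=T_sK$ for small $s$, and $\Lambda T_sK$ is a trigonometric polynomial in $s$. Hence $s\mapsto T_sK$ is real analytic. The same is true for every element of $\mathcal M$. We conclude:

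(∗∗) Two elements of $\mathcal M$ that agree on $I\times I$ for a half circle $I$ are equal.

To see this, test the shifted difference against a function compactly supported in the interior of $I\times I$. The result vanishes for small shifts, hence for all shifts. The shifted squares cover $\mathbb T^2$ up to a null set.

**Step 5: Reflections.** Let $\theta$ be a reflection of $\mathbb T$ that exchanges two half circles $I$ and $\theta I$. The measure $\mathcal G$ is Markovian in time and reversible. So $\mathbf E[Y\cdot\theta Y]\ge0$ for every bounded real function $Y$ of both replicas on $I$.

Let $\mathcal E_\varepsilon$ be the event that $(C,C',Q)$ is within $\varepsilon$ of $(K,K,r)$ in $L^2(I\times I)$. It is not negligible. The Schwarz inequality gives $\mathbf P(\mathcal E_\varepsilon\cap\theta\mathcal E_\varepsilon)\ge\mathbf P(\mathcal E_\varepsilon)^2$, so the intersection is not negligible either. By compactness of $\mathcal A$, some $K_1\in\mathcal M$ agrees with $K$ on $I\times I$ and with $\theta K\theta$ on $\theta I\times\theta I$. Since $\theta K\theta\in\mathcal M$, two applications of (∗∗) give $K=K_1=\theta K\theta$. As $\theta$ is arbitrary, $K(t,t')$ is an even function of $t-t'$.

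By (∗∗) and Step 2, $(K,K,r)$ is the only admissible triple with its restriction to $I\times I$. Choose a subsequence along which $\mathbf P(\mathcal E_\varepsilon\cap\theta\mathcal E_\varepsilon)=e^{-o(N)}$. Conditionally on this event, $(C,C',Q)$ then concentrates on a neighborhood of $(K,K,r)$ which shrinks as $\varepsilon\downarrow0$.

For $u\in L^2(I)$ apply reflection positivity to $Y_i:=\mathbf 1_{\mathcal E_\varepsilon}(u,\sigma_i-\sigma_i')$ and average over $i$:

$$0\le\mathbf E\big[(u\otimes\theta u,\;C+C'-Q-Q^{T})\,\big|\,\mathcal E_\varepsilon\cap\theta\mathcal E_\varepsilon\big].$$

In the limit we get $(u\otimes\theta u,K-r)\ge0$. Since $q\le r$, the function $D:=K-q$ satisfies

$$\iint_{[0,\beta/2]^2}u(t)u(t')D(t+t')\,dt\,dt'\ge0.$$

By Widder's theorem [Wi41, Ch. VI], $D$ is on $(0,\beta)$ the two-sided Laplace transform of a positive measure. As $D(\tau)=D(\beta-\tau)$, it is reflection positive. Finally, (3.10) and $\Gamma(q)=q$ give (3.4). ∎

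**Remark 3.3.** (i) In [MW25, Thm. 2.6] the reduction to a scalar order parameter was obtained conditionally on the shift invariance of the self-overlap; see the discussion in [MW26a]. We need the stronger fact that the *connected* part $D$ is reflection positive.

(ii) The combination of reflections with unique continuation is modeled on the method of Lopes [Lp96] for the symmetry of minimizers.

## 4 A criterion for marginal stability

The number $1-\Gamma'(q)$ is known as the replicon eigenvalue. A solution is called *marginally stable* if it vanishes, that is, if

$$\mathbb E\,\varphi_D''(X)^2=1.\tag{4.1}$$

The following theorem derives (4.1) from a bound on the single number $\chi[D]$. No estimate of higher derivatives of $\varphi_D$ is needed. This is what makes it usable as $\beta\to\infty$.

**Theorem 4.1 (On the support of the Parisi measure).** *Let $(D,\mu)$ be a solution with $q>0$.*

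*(a) We have $\chi[D]\ge1$ and $\int_0^qm(t)\,dt\le1$.*

*(b) If $\chi[D]\le1+\eta$ with $\eta:=1/2000$, then $\operatorname{supp}\mu=[0,q]$, and (4.1) holds.*

*Proof.* Write $\varphi:=\varphi_D$ and $\chi_0:=\chi[D]$. Let $A_t,A_t',A_t''$ be the second, third, and fourth $x$-derivatives of $\Phi$ at $(t,X_t)$. Itô's formula gives

$$dA=A'\,dW-mA^2dt,\qquad dA'=A''\,dW-3mAA'\,dt.$$

On an open interval on which $m$ is constant we therefore have

$$\Gamma''=\mathbb E[A'^2-2mA^3],\qquad\Gamma'''=\mathbb E[A''^2-12mAA'^2+6m^2A^4].\tag{4.2}$$

Note that $\mathbb E A_t'^2>0$ for $t>0$, since $\Phi_x(t,\cdot)$ is bounded and not constant. The function $S(t):=\mathbb EA_t$ satisfies $S'=-m\Gamma'$. By (3.3), $S\le\sqrt{\Gamma'}\le1$ on the support.

**Step 1: The support contains $0$.** Suppose that its minimum $a$ is positive. On $(0,a)$ we have $m=0$, so $\Gamma''>0$. With $\Gamma(0)=0$ and $\Gamma(a)=a$ this gives $\Gamma'(a)>1$, contrary to (3.3).

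Thus $S\le S(0)\le1$. Moreover, $\Gamma'=1$ almost everywhere on the support. On each gap of the support, $m$ is constant and $\Gamma'$ has mean $1$. Hence

$$\int_0^qm=\int_0^qm\Gamma'=S(0)-S(q)\le1-S(q).\tag{4.3}$$

**Step 2: We have $\chi_0\ge1$, and under the hypothesis of (b) also $S(q)\ge1-5\eta$.** If $q$ is an accumulation point of the support, then $1=\Gamma'(q)\le\chi_0S(q)$. Both claims follow.

Otherwise let $(a,q)$ be the last gap, $L:=q-a$, and $m$ the constant value on it. Fix $t\in[a,q)$ and put $s:=q-t$. Given $X_t=x$, the variable $X_q$ has a density proportional to $\exp\big(m\varphi(y)-(y-x)^2/(2s)\big)$. The conditional mean of $\varphi'(X_q)$ is $\Phi_x(t,x)$. Differentiating in $x$ gives

$$\mathrm{Cov}\big(\varphi'(X_q),X_q\mid X_t\big)=sA_t.$$

Since $\varphi'$ is increasing and $\chi_0$-Lipschitz, its conditional variance is at most $\chi_0sA_t$. Taking the expectation yields

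$$q-\Gamma(t)\le\chi_0\,s\,S(t).\tag{4.4}$$

For $t=a$ this reads $1\le\chi_0S(a)$. This completes the proof of (a).

By (4.4) we have $\Gamma(t)-a\ge L-\chi_0s$. So

$$S(t)=S(a)-m(\Gamma(t)-a)\le1-m(L-\chi_0s).$$

Insert this into (4.4) and integrate over the gap. By the last condition in (3.3), the left side gives $L^2/2$. We obtain

$$\tfrac12\le\tfrac12\chi_0-\chi_0\,mL\big(\tfrac12-\tfrac13\chi_0\big).$$

For $1\le\chi_0\le1+\eta$ this implies $mL\le4\eta$. Hence $S(q)=S(a)-mL\ge1-5\eta$.

**Step 3: Estimates for $0<t<q$.** From now on we assume the hypothesis of (b). By (4.3), $\int_0^qm\le5\eta$. The equation for $A$, started from any point $(t,x)$, shows that $u(t):=\sup_x\Phi_{xx}(t,x)$ satisfies $u(t)\le\chi_0+\int_t^qmu^2$. Hence

$$\Phi_{xx}\le\frac{\chi_0}{1-5\eta\chi_0}\le\bar c:=1+7\eta,\qquad\mathbb E(\bar c-A_t)^2\le\bar c\,(\bar c-S(q))\le13\eta.\tag{4.5}$$

Put $y:=\mathbb EA_t'^2$ and $z:=\mathbb EA_t''^2$. As a function of the Brownian path, $X_t$ is Lipschitz for the Cameron–Martin norm with constant $\sqrt t\,\exp(\bar c\int m)\le\sqrt{2t}$. Also $\mathbb EA_t'=0$ by symmetry. So the Gaussian Poincaré inequality gives

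$$y\le2tz.\tag{4.6}$$

Let $e^{-V}$ be the density of $X_t$. By Girsanov's theorem and (3.2),

$$e^{-V(x)}=\frac{e^{-x^2/(2t)+m(t)\Phi(t,x)}}{\sqrt{2\pi t}}\;\mathbb E\exp\Big(-\int_{[0,t]}\Phi\big(s,\tfrac stx+B_s\big)\,dm(s)\Big),$$

where $B$ is a Brownian bridge on $[0,t]$ and $dm=\beta\mu$. Differentiate $V$ twice. The contribution of $m(t)\Phi$ and the variance term are nonpositive. Therefore

$$V''\le1/t+\bar c\,m(t).\tag{4.7}$$

Let $f:=\bar c-\Phi_{xx}(t,\cdot)$, with all expectations taken at $X_t$. Integration by parts gives

$$\mathbb E[f'^2V'^2]=\mathbb E[2f'f''V'+f'^2V'']\le\tfrac12\mathbb E[f'^2V'^2]+2z+y\sup V''.$$

By (4.6) and (4.7) we get $\mathbb E[f'^2V'^2]\le8z+2\bar c\,m(t)y$. A second integration by parts gives $y=\mathbb E[f(f'V'-f'')]$. With (4.5) we conclude

$$y\le\sqrt{13\eta}\,\Big(\sqrt z+\sqrt{8z+2\bar c\,m(t)y}\Big).\tag{4.8}$$

**Step 4: There is no gap.** On a gap, $\Gamma'$ has mean $1$ and is at most $1$ at both endpoints. So it attains its maximum at an interior point $t$, where $\Gamma''=0$ and $\Gamma'''\le0$.

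The first relation and (4.2) give $m=y/(2\mathbb EA^3)$. Since $\mathbb EA^3\ge(1-5\eta)^3$, we have $\bar c\,m\le0.51\,y$. The second relation then gives $z\le12\bar c\,my\le7y^2$. Now (4.8) yields

$$y\le\sqrt{13\eta}\,\big(\sqrt7+\sqrt{58}\big)\,y<0.83\,y,$$

which is impossible.

So the support is $[0,q]$. Then $\Gamma(t)=t$ on this interval, and $\Gamma'(q)=1$ is (4.1). ∎

**Remark 4.2.** Gaps were excluded through the shape of $\Gamma$ already in the classical case [Zh25, Lo26, Pe26]. There the final condition is the explicit function $\ln\cosh$. Here $\varphi_D$ is not explicit and $m$ may be as large as $\beta$. Steps 2 and 3 deal with these two difficulties.

## 5 The critical field

We now verify the hypothesis of Theorem 4.1(b) near the critical field. For an even measurable $D:\mathbb R\to[0,\infty)$ that is bounded and integrable, consider the zero-field model of Section 2 on $[-\ell,\ell]$ with free boundary conditions. Let $G_D^\infty$ be the increasing limit of its two-point function as $\ell\to\infty$. We define

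$$\mathcal B:=\Big\{b>0:\text{ some }D\le1\text{ satisfies }G_D^\infty\le D\text{ and }\int D\le1\Big\},\qquad b_c:=\inf\mathcal B.\tag{5.1}$$

**Lemma 5.1 (Bounds on $b_c$, and trial kernels).**

*(a) We have $1\le b_c\le2$.*

*(b) Let $b>0$, $b'\in\mathcal B$, $\lambda:=b/b'$, and $\varepsilon>\max\{0,\lambda^{-1}-\lambda\}$. There is a compactly supported $D'\le1$ such that, at field $b$ and for all large $\beta$,*

$$\int D'\le\min\{\lambda,\lambda^{-1}\},\qquad\int_{\mathbb T}(G_{D'}-D')_+\le\varepsilon.\tag{5.2}$$

*Proof.* (a) We have $G_D^\infty(\tau)\ge G_0^\infty(\tau)=e^{-2b|\tau|}$, whose integral is $1/b$. So $b_c\ge1$.

Now let $b=2$ and $\int D\le1$. Lemma 2.1 holds also on $[-\ell,\ell]$. With $D_1=0$ it shows that the largest row integral $s$ of the two-point function obeys $s\le\frac12+\frac12s$. So $\int G_D^\infty\le1$. The iterates $D_0:=0$, $D_{k+1}:=G^\infty_{D_k}$ therefore increase to a fixed point with integral at most $1$. Thus $2\in\mathcal B$.

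(b) Let $D$ be as in (5.1) for the field $b'$. Rescaling time shows that the kernel $\lambda^2D(\lambda\,\cdot)$ has, at field $b$, a two-point function bounded by $D(\lambda\,\cdot)$. Put

$$D'(\tau):=\min\{\lambda^2,1\}\,D(\lambda\tau)\,\mathbf 1_{|\tau|\le R}.$$

Then $G_{D'}^\infty\le D(\lambda\,\cdot)$, and $\int(D(\lambda\,\cdot)-D')<\varepsilon$ for large $R$.

Since $D'$ has finite range, a power of the associated transfer operator has an integral kernel bounded above and below. So the correlations decay exponentially, uniformly in $\beta$, and $G_{D'}\to G^\infty_{D'}$ in $L^1$. ∎

**Theorem 5.2 (On the solutions at low temperature).** *There is $\delta\in(0,\frac1{10}]$ such that the following holds for every solution $(D,\mu)$, provided that $\beta$ is sufficiently large depending on $b$.*

*(a) If $b>b_c$, then $q=0$.*

*(b) If $b<b_c$, then $q\ge q_0(b)>0$.*

*(c) If $b_c-\delta<b<b_c$, then $\chi[D]\le1+1/2000$. Consequently $\operatorname{supp}\mu=[0,q]$, and the solution is marginally stable.*

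*Proof.* We begin with (b). Suppose that $q_n\to0$ for solutions at $\beta_n\to\infty$. Along a subsequence, $D_n\to D$ locally uniformly, and $\int D\le1$. By (3.5), $q_n+D_n\ge G_{D_n}$. Cutting the circle and using the Griffiths inequality gives $D\ge G_D^\infty$. So $b\in\mathcal B$, a contradiction.

For (a) and (c) let $D'$ be as in (5.2), and put

$$D_1:=\min\{D,D'\},\qquad\Delta:=D-D_1,\qquad a:=\int\Delta\le1,\qquad\chi_1:=\chi[D_1].$$

Average (2.3) over $x=X$ and use (3.4). This gives $D\le G_{D_1}+G_{D_1}*\Delta*D$. Since $G_{D_1}\le G_{D'}$, we get

$$\Delta\le(G_{D'}-D')_++G_{D_1}*\Delta*D.$$

We integrate this and use $\int D\le1$. We also integrate (2.3) at $x=0$. The outcome is

$$a\le\varepsilon+\chi_1a,\qquad\chi[D]\le\chi_1+\chi_1a\,\chi[D],\qquad\chi_1\le\chi[D']\le\int D'+\varepsilon.\tag{5.3}$$

(a) Choose $b'<b$, so that $\int D'\le1/\lambda<1$. Here $\varepsilon$ may be arbitrarily small. By (5.3), $\chi_1$ stays below a constant smaller than $1$, and $a=O(\varepsilon)$. So $\chi[D]<1$ for small $\varepsilon$. Theorem 4.1(a) gives $q=0$.

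(c) Choosing $b'$ close to $b_c$, we may take $\varepsilon=3\delta$. Suppose that $a>0$, and note that $\int D_1\le1-a$. There are two cases.

- If $\int D'\le1-a/2$, then $\chi_1\le1+\varepsilon-a/2$ by (5.3).
- Otherwise $\int(D'-D_1)\ge a/2$, and Lemma 2.2 gives $\chi_1\le1+\varepsilon-c(a/2)$.

In both cases the first inequality in (5.3) yields

$$a\min\{a/2,\,c(a/2)\}\le2\varepsilon.$$

So $a\to0$ as $\delta\downarrow0$, uniformly over the solutions. Finally, (5.3) gives

$$\chi[D]\le\frac{1+\varepsilon}{1-(1+\varepsilon)a},$$

which is at most $1+1/2000$ for small $\delta$. The last claim follows from (b) and Theorem 4.1(b). ∎

## 6 The absence of a gap below the critical field

Marginal stability and Lemma 2.3 will give the desired inequality at every low temperature. To let $\beta\to\infty$ we must exclude that a part of $\int D$ escapes to infinite times. Such a part would contribute to $\widehat D(0)$ without representing an excitation. We extend kernels by zero outside $[-\beta/2,\beta/2]$.

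**Lemma 6.1 (No escape to infinite times).** *Let $b_c-\delta<b<b_c$. Let $(D_n,\mu_n)$ be solutions at $\beta_n\to\infty$ such that $D_n\to D$ locally uniformly. Then $D_n\to D$ in $L^1(\mathbb R)$.*

*Proof.* By Scheffé's lemma it suffices to consider a subsequence with $\int D_n\to\int D+a$, $a\ge0$, and to show that $a=0$.

Let $X^{(n)}$ be the field in (3.4). These variables are tight by Theorem 4.1(a). Write $W_t=tZ/\sqrt{q_n}+B_t$, with a standard Gaussian $Z$ and an independent bridge $B$. The drift increases with $x$, so $X^{(n)}$ increases with $Z$ at rate at least $\sqrt{q_n}$. Hence its density is at most $(2\pi q_0)^{-1/2}$. We may assume that $X^{(n)}$ converges in law to a variable $X$ with a bounded density.

The functions $\varphi'_{D_n}$ are odd, $2$-Lipschitz, and concave on $[0,\infty)$. We may assume that they converge locally uniformly to a function $\psi$. By concavity, $\varphi_{D_n}''(x_n)\to\psi'(x)$ whenever $x_n\to x$, except for countably many $x$. So (3.5) and (4.1) give

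$$\mathbb E\,\psi'(X)=\int D+a,\qquad\mathbb E\,\psi'(X)^2=1.\tag{6.1}$$

Next consider the model on the line with kernel $D$ and field $h>0$, as the limit of free boundary conditions. Let $M(h)$ be its magnetization and $g_h$ its truncated two-point function. All truncated two-point functions in finite volume are dominated by $G_D^\infty$, and $\int G_D^\infty\le\liminf\chi[D_n]\le2$. By dominated convergence, $M$ is Lipschitz and $M'(h)=\int g_h$ almost everywhere. The pressure is therefore differentiable in $h$. By the FKG argument of Lebowitz and Martin-Löf [LM72], the Gibbs measure at field $h$ is unique.

Fix $x>0$. On a bounded interval, the conditional laws of $\langle\cdot\rangle_{D_n,x}$ have densities with respect to the free bridge that are bounded uniformly in $n$. So local limits exist along subsequences. The field exerted at a fixed time $t$ by distant times is

$$\int_{|s|>L}D_n(t-s)\,\sigma_s\,ds.$$

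Its mean tends to $a\psi(x)$ as $n\to\infty$ and then $L\to\infty$. Its variance is at most $\chi[D_n]\int_{|s|>L}D_n(t-s)^2ds=O(1/L)$. So every local limit is a Gibbs measure for $D$ with the constant field $h(x):=x+a\psi(x)$. By uniqueness,

$$\psi(x)=M(h(x)),\qquad G_{D_n,x}(\tau)\to g_{h(x)}(\tau).\tag{6.2}$$

Put $\gamma(x):=\int g_{h(|x|)}$. The first relation in (6.2) gives $\psi'=\gamma\,(1+a\psi')$ almost everywhere. The functions $G_{D_n,x}(\tau)$ are monotone in $|x|$, and $X$ has no atoms. So the second relation and (3.4) give $\int D=\mathbb E\,\gamma(X)$. With (6.1) we obtain

$$a=\mathbb E\big[\psi'(X)-\gamma(X)\big]=a\,\mathbb E\,\frac{\psi'(X)^2}{1+a\psi'(X)}.$$

For $a>0$ the last expectation would be strictly smaller than $1$. Hence $a=0$. ∎

We can now prove the main result.

**Theorem 6.2 (The gapless quantum spin glass).** *Let $b_c\in[1,2]$ be given by (5.1) and $\delta>0$ by Theorem 5.2. Let $K$ be any zero-temperature autocorrelation of the model (1.1).*

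*(a) If $b>b_c$, then $q_{\rm EA}=0$. If $b<b_c$, then $q_{\rm EA}>0$.*

*(b) If $b_c-\delta<b<b_c$, then $\chi(0)\le1$ and*

$$\chi(0)-\chi(\omega)\ge\frac{|\omega|}4\qquad(|\omega|\le1).\tag{6.3}$$

*(c) For these fields $\rho((0,E])>0$ for every $E>0$. More precisely,*

$$\limsup_{E\downarrow0}\frac{\rho((0,E])}{E^2}\ge\frac1{8\pi},\qquad\limsup_{\tau\to\infty}\tau^2\big(K(\tau)-q_{\rm EA}\big)\ge\frac1{4\pi}.\tag{6.4}$$

*Proof.* Extend the functions $q+D$ periodically. They belong to the compact space of $2b$-Lipschitz functions $\mathbb R\to[0,1]$ with locally uniform convergence. By Theorem 3.2(b) and the weak compactness of probability measures on this space, $K$ is a mixture of functions

$$q+D=\lim_n(q_n+D_n),$$

where $(D_n,\mu_n)$ are solutions at $\beta_n\to\infty$. Each such limit has $\int D\le1$ and $D(\tau)\le1/(2|\tau|)$. So $q_{\rm EA}$ is the mean of $q$, and $\chi$ is the mean of $\widehat D$. Part (a) now follows from Theorem 5.2(a),(b).

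(b) Let $(D,\mu)$ be a solution at large $\beta$, and let $\omega\in(2\pi/\beta)\mathbb Z$. Put

$$d:=\widehat D(0)-\widehat D(\omega)\ge0,\qquad w:=\frac{\omega^2}{4b},\qquad G:=G_{D,X}.$$

By (3.4), $d$ is the mean of the nonnegative variable $\widehat G(0)-\widehat G(\omega)$. Moreover, $\widehat G(0)=\varphi_D''(X)\le\chi[D]$. So marginal stability gives

$$\mathbb E\big[\widehat G(0)\widehat G(\omega)\big]=1-\mathbb E\big[\widehat G(0)\big(\widehat G(0)-\widehat G(\omega)\big)\big]\ge1-\chi[D]\,d.$$

Averaging (2.4) over $X$ therefore yields $d\ge(1-\chi[D]\,d)(d+w)$. The terms equal to $d$ cancel, and we are left with

$$\chi[D]\,d\,(d+w)\ge w.$$

Since $d(d+w)\le(d+w/2)^2$, this implies

$$d\ge\frac{|\omega|}{2\sqrt{b\,\chi[D]}}-\frac{\omega^2}{8b}.$$

For $0.9\le b\le2$, $\chi[D]\le1+1/2000$, and $|\omega|\le1$, the right side is at least $|\omega|/4$.

By Lemma 6.1, $\widehat D_n\to\widehat D$ uniformly on $\mathbb R$. The frequencies $(2\pi/\beta_n)\mathbb Z$ become dense. So every limit $D$ obeys $\widehat D(0)-\widehat D(\omega)\ge|\omega|/4$ for $|\omega|\le1$. Taking the mixture proves (6.3).

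(c) Let $\omega>0$. We have

$$\chi(0)-\chi(\omega)=\int_{(0,\infty)}\frac{2\omega^2\,\rho(dE)}{E(E^2+\omega^2)}=2\int_0^\infty(1-\cos\omega\tau)\big(K(\tau)-q_{\rm EA}\big)\,d\tau.$$

If $\rho((0,E])\le\kappa E^2$ for small $E$, then the first integral is at most $2\pi\kappa\omega+O(\omega^2)$, because its integrand decreases in $E$. If $K(\tau)-q_{\rm EA}\le\kappa/\tau^2$ for large $\tau$, then the last expression is at most $\pi\kappa\omega+O(\omega^2)$. Comparison with (6.3) gives (6.4). ∎

**Remark 6.3.** (i) The theorem concerns the Hamiltonian (1.1) itself. No perturbation is added, and no uniqueness of the optimizers in (3.1) is assumed.

(ii) The cancellation in the proof of (b) is the mechanism identified in [MH93, AM12]. There it is combined with an expansion of the self-energy in $\omega^2$. Lemma 2.3 replaces that expansion by an inequality.

(iii) The weight in (6.4) lies at strictly positive energies. It is distinct from the atom at $E=0$, which describes the frozen magnetizations.

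## 7 Concluding remarks and open problems

We have shown that the quantum SK glass is gapless on an interval of transverse fields, and that the cause is the continuous breaking of replica symmetry. Three questions remain open.

First, gaplessness is predicted for all $0<b<b_c$. Our $\delta$ is small, because Theorem 4.1 requires $\chi[D]$ to be close to $1$. An extension requires, above all, a proof that the top of the support of $\mu$ is never isolated.

Second, the predicted law is $\chi(0)-\chi(\omega)\asymp|\omega|$, and we have proved only the lower bound. The upper bound would follow from a reverse of Lemma 2.3 with a larger coefficient of $\omega^2$.

Third, we let $N\to\infty$ before $\beta\to\infty$. We make no claim about the opposite order of limits, or about the lowest eigenvalue spacing of $H_N$ at finite $N$.

## Appendix A The random-current inequality

We prove Lemma 2.1 for a finite Ising ferromagnet. The continuous-time statement, on the circle or on an interval, follows by discretization.

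Let the bonds consist of two families $E_1$ and $E_2$, where parallel bonds are allowed. In the application, $E_1$ contains the nearest-neighbor bonds and those of $D_1$, and $E_2$ contains those of $D-D_1$. Write $\Delta_{ss'}$ for the couplings in $E_2$. By symmetry we may take $x\ge0$, and we represent the field by bonds to a ghost site $\mathfrak g$.

A current $n$ assigns a nonnegative integer to each bond. Its weight is $w(n)=\prod_eJ_e^{n_e}/n_e!$, and $\partial n$ is the set of sites of odd degree. We use the switching lemma [Ai82, ADS15] in the following form. If $n'$ is restricted to a family $E'$ of bonds, then for every function $Y$ of $n+n'$,

$$\sum_{\partial n=A,\ \partial n'=\{u,v\}}w(n)w(n')\,Y=\sum_{\partial n=A\triangle\{u,v\},\ \partial n'=\emptyset}w(n)w(n')\,Y\,\mathbf 1[u\leftrightarrow v\text{ in }E'].$$

Connections here use the bonds on which $n+n'>0$.

*Zero field.* Let $Z,\langle\cdot\rangle$ refer to $E_1\cup E_2$, and let $Z_1,\langle\cdot\rangle_1$ refer to $E_1$. With $n'$ restricted to $E_1$, switching gives

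$$ZZ_1\big(\langle\sigma_u\sigma_v\rangle-\langle\sigma_u\sigma_v\rangle_1\big)=\sum_{\partial n=\{u,v\},\ \partial n'=\emptyset}w(n)w(n')\,\mathbf 1[u\not\leftrightarrow v\text{ in }E_1].$$

The current $n$ contains a path from $u$ to $v$. On the indicated event this path leaves the $E_1$-cluster of $u$ through an $E_2$-bond $(s,s')$, with $u\leftrightarrow s$ in $E_1$. Lower $n$ by one on this bond. This extracts a factor at most $\Delta_{ss'}$, changes the sources by $\{s,s'\}$, and does not affect connections in $E_1$. Switching the pair $\{u,s\}$ and summing over oriented bonds gives

$$\langle\sigma_u\sigma_v\rangle\le\langle\sigma_u\sigma_v\rangle_1+\sum_{s,s'}\langle\sigma_u\sigma_s\rangle_1\,\Delta_{ss'}\,\langle\sigma_{s'}\sigma_v\rangle.\tag{A.1}$$

*Positive field.* By switching, the truncated correlation is

$$G(u,v)=Z^{-2}\sum_{\partial n=\{u,v\},\ \partial n'=\emptyset}w(n)w(n')\,\mathbf 1[u\not\leftrightarrow\mathfrak g].$$

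Condition on the set $R$ of sites not connected to $\mathfrak g$. Both currents vanish on the bonds leaving $R$, and they are otherwise unconstrained inside $R$. This gives the representation of Aizenman and Fernández [AF86],

$$G(u,v)=\sum_Rp(R)\,\langle\sigma_u\sigma_v\rangle^R.\tag{A.2}$$

Here $p$ is the law of $R$ for two sourceless currents, which does not depend on $u,v$. The symbol $\langle\sigma_u\sigma_v\rangle^R$ denotes the zero-field correlation on $R$, taken to be zero unless $u,v\in R$.

Apply (A.1) on $R$. By the Griffiths inequality, the two $E_1$-correlations on $R$ are bounded by those on the full set of sites. Averaging over $R$ and using (A.2) on both sides yields (2.3). ∎
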